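# The sharp Jackson theorem for log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be any isotropic log-concave probability measure on $\mathbb R^d$. We prove that every 1-Lipschitz function lies within $C/\log(2+n/\log 2d)$, in $L^2(\mu)$, of a polynomial of degree $n$. This is optimal, up to the universal constant, for every $n$ and $d$. Thus the degree needed for a small accuracy $\varepsilon$ is $e^{\Theta(1/\varepsilon)}\log 2d$. The main new tool is a Carleman-type estimate for the heat equation with dimension-free constants.

## 1. Introduction

Let $\mathcal P_n$ denote the polynomials on $\mathbb R^d$ of total degree at most $n$, and put
$$E_n(f;\mu)=\inf_{P\in\mathcal P_n}\|f-P\|_{L^2(\mu)}.$$
A *Jackson theorem* bounds $E_n(f;\mu)$ in terms of $\nabla f$. Such bounds govern the truncation error of polynomial methods under a Gibbs measure $\mu=e^{-V}dx$.

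Breden and Chu [1] developed these methods beyond the classical orthogonal polynomials, for even polynomial potentials on the line. We ask what holds in arbitrary dimension, with neither a three-term recurrence nor a product structure, when $V$ is only assumed convex. Define
$$\Psi(n,d)=\sup_{\mu,f}E_n(f;\mu),$$
where $f$ is 1-Lipschitz and $\mu$ is a log-concave probability measure on $\mathbb R^d$ that is isotropic (mean zero, covariance $I$).

### Previously known results

- **Degree zero.** The bound $\Psi(0,d)\le C$ is a form of the Kannan–Lovász–Simonovits (KLS) conjecture. It was recently proved by Bizeul, Klartag and Lehec [4], building on work of Song and Zhang; see also [5].
- **Dimension one.** $\Psi(n,1)\le C/\log(2+n)$. This goes back to Freud–Giroux–Rahman and Lubinsky; see [2, 3, 9].
- **Products.** For the product of $d$ two-sided exponential measures, Bizeul and Klartag [2] obtained the rate $C\log\log d/\log n$.
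- **Uniformly log-concave measures.** Bizeul and Klartag have announced the Gaussian rate $n^{-1/2}$; see [11, Appendix A]. Related results for high-temperature spin systems are in [10].
- **General log-concave measures.** Bizeul and Klartag [3] showed that the approximation rate governs the risk of polynomial estimators in Lipschitz regression. For general $\mu$ they record only that the rate tends to zero. Constructions in the style of [12] give degrees growing at least polynomially with the number of relevant variables.

I know of no earlier bound for general log-concave measures that reaches a small fixed accuracy with degree $d^{o(1)}$.

### New results

Throughout, $c,C,c_0,C_0,\dots$ are positive universal constants.

**Theorem 1.** *For all $d\ge1$ and $n\ge0$, every isotropic log-concave $\mu$ on $\mathbb R^d$, and every Lipschitz $f$,*
$$E_n(f;\mu)\le \frac{C\,\|\nabla f\|_{L^2(\mu)}}{\log(2+n/\log 2d)}+Ce^{-\sqrt n}\,\|f\|_{L^4(\mu)}.$$

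**Theorem 2.** *Let $\mu$ be the isotropic product of $d$ two-sided exponential measures. For every $n\ge0$ there is a 1-Lipschitz $f$ with $E_n(f;\mu)\ge c/\log(2+n/\log 2d)$.*

A 1-Lipschitz function of mean zero has $\|f\|_4\le C$, by the KLS theorem applied to $f$ and $f^2$. Therefore, for all $n$ and $d$,
$$\boxed{\ \Psi(n,d)\asymp\frac1{\log\left(2+n/\log 2d\right)}\ }$$
In particular, no dimension-free rate exists, and $\Psi(n,d)\to0$ exactly when $n/\log 2d\to\infty$. For $n\ge\log^2 2d$, every isotropic log-concave measure achieves the one-dimensional rate $1/\log n$.

**Corollary 3.** *Let $\mu$ be isotropic and log-concave, $\Gamma\ge1$ and $0<\varepsilon<1$. Suppose that for every $\delta>0$ the $\delta$-neighbourhood of a Borel set $A$ has measure at most $\mu(A)+\Gamma\delta$. Then $1_A$ is within $\varepsilon$ in $L^1(\mu)$ of a polynomial of degree at most $\exp(C\Gamma\varepsilon^{-3/2})\log 2d$.*

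*Proof.* Take $\delta=\varepsilon/(2\Gamma)$ and $f=(1-\operatorname{dist}(\cdot,A)/\delta)_+$. Then $\|f-1_A\|_1\le\varepsilon/2$, $\|\nabla f\|_2^2\le2\Gamma^2/\varepsilon$ and $\|f\|_4\le1$. Apply Theorem 1. ∎

By $L^1$ polynomial regression [13], for fixed $\Gamma$ and $\varepsilon$ such sets can be agnostically learned in time $d^{O(\log d)}$ under every isotropic log-concave distribution.

### Method

By duality, we must show that a function $h\perp\mathcal P_n$ has high frequency. We measure frequency by the decay rate $\lambda(s)$ of $h\mu$ under the heat flow. Klartag and Putterman [6] proved that $\lambda$ is monotone when the reference measure is log-concave. A use of their work for low-degree approximation is described in [10].

Monotonicity gives no gain where $V$ is flat. We therefore let the reference measure move, in the spirit of Carleman's convex weights (compare [17]). Its potential is a smoothed maximum of tangent planes, each with a cone added. We show that $\sqrt\lambda$ then gains a constant each time $s$ is divided by a constant. There are about $\log(n/\log2d)$ such steps. The KLS theorem is used as an input.

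## 2. Tools

Let $\gamma_s$ be the centred Gaussian density of covariance $sI$, and let $T_sF=F*\gamma_s$. We identify measures with their densities, and write $M[v]=v\cdot Mv$. A density $e^{-V}$ is *$\kappa$-uniformly log-concave* if $V-\kappa|x|^2/2$ is convex. We use the following known results.

**(T1)** (KLS theorem [4].) Every log-concave probability measure satisfies $\operatorname{Var}_\mu f\le C_0\|\operatorname{Cov}\mu\|_{\rm op}\int|\nabla f|^2d\mu$.

**(T2)** (Borell's lemma [19].) A log-concave vector $X$ satisfies $\mathbb P(|X|>t(\mathbb E|X|^2)^{1/2})\le Ce^{-ct}$. There is $c_0\in(0,\frac12]$ such that, if $X$ is also centred with covariance at most $2I$, then $\log\mathbb Ee^{b\cdot X}\le1$ for $|b|\le4c_0$.

**(T3)** ([14]; see also [3, §2].) For log-concave $\mu$ and $P\in\mathcal P_n$, we have $\|P\|_{L^4(\mu)}\le C^n\|P\|_{L^2(\mu)}$.

**(T4)** ([15, 16].) We use the Prékopa–Leindler inequality and the Brascamp–Lieb inequality $\operatorname{Var}_{e^{-V}}f\le\int(\nabla^2V)^{-1}[\nabla f]\,e^{-V}$. A $(1/s)$-uniformly log-concave probability measure satisfies
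$$\operatorname{Var}f\le s\!\int|\nabla f|^2,\qquad \operatorname{Ent}f^2\le2s\!\int|\nabla f|^2,$$
and its convolution with $\gamma_t$ is $1/(s+t)$-uniformly log-concave.

The next lemma is a standard consequence of (T1) and Eldan's stochastic localization [7, 8].

**Lemma 4.** *Let $X$ be isotropic and log-concave, and let $Y=X+\sqrt\sigma Z$ with $Z$ an independent standard Gaussian. Then*
$$\mathbb P\big(\|\operatorname{Cov}(X\mid Y)\|_{\rm op}>2\big)\le Cde^{-c\sigma}.$$

*Proof.* The matrix $\operatorname{Cov}(X\mid Y)$ has the law of $A_{1/\sigma}$, where $A_t$ is the covariance process of stochastic localization:
$$A_0=I,\qquad dA_t=\sum_iH_i\,dB_t^i-A_t^2\,dt,\qquad H_i=\mathbb E_t[\bar X_i\,\bar X\otimes\bar X].$$
Here $\mathbb E_t$ integrates against a log-concave measure of covariance $A_t$, and $\bar X=X-\mathbb E_tX$. Stop the process when $\|A_t\|_{\rm op}$ reaches 2.

For a unit vector $v$, put $H=\sum_iv_iH_i$. By Cauchy–Schwarz and (T1),
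$$\sum_i|H_iv|^2=\|H\|_{HS}^2=\mathbb E_t\big[(v\cdot\bar X)H[\bar X]\big]\le\sqrt{32C_0}\,\|H\|_{HS}.$$
So $\sum_iH_i^2\le32C_0I$. For an integer $p\ge2$, Itô's formula bounds the drift of $\operatorname{tr}A_t^p$ by
$$\tfrac{p(p-1)}2\operatorname{tr}\Big(A_t^{p-2}\sum_iH_i^2\Big)\le16C_0p^2(d+\operatorname{tr}A_t^p).$$
By Grönwall's and Markov's inequalities, the process stops before time $1/\sigma$ with probability at most $2d\,2^{-p}e^{16C_0p^2/\sigma}$. Take $p=\lfloor\sigma/(64C_0)\rfloor$; the lemma is trivial for bounded $\sigma$. ∎

## 3. Heat flow with a moving reference measure

Let $w\in L^1(\mathbb R^d)$, and let $e^{-W(\cdot,\tau)}$, $\tau>0$, be integrable log-concave functions. Define functions of $(y,s,\tau)$ by
$$m=e^{-U}=T_se^{-W(\cdot,\tau)},\qquad u=\frac{T_sw}{m},\qquad q=-\partial_\tau U,$$
and let $L=\Delta-\nabla U\cdot\nabla$, acting in $y$. We need two cases.

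- **(A)** $e^{-W}=\mu$ does not depend on $\tau$, and $w=h\mu$ with $h$ bounded.
- **(B)** $W$ is smooth, its derivatives grow at most polynomially in $x$, and $e^{-W}$ has Gaussian decay, all locally uniformly in $\tau$. The function $w$ is bounded with compact support.

The *posterior at $y$* is the probability measure proportional to $e^{-W(x,\tau)}\gamma_s(y-x)\,dx$. It is $(1/s)$-uniformly log-concave. Hence its covariance is at most $sI$, and its mean is 1-Lipschitz in $y$.

The derivatives of $U$ and $u$ are polynomials in posterior expectations of polynomially bounded functions. They therefore grow at most polynomially in $y$, while $m$ decays exponentially. This justifies the differentiations and integrations by parts below.

**Lemma 5.** *Let $\phi(s)=\int u^2m\,dy$, evaluated at $\tau=s$. Then*
$$\phi'=\int u(Lu-qu)\,m=-\int(|\nabla u|^2+qu^2)\,m,\tag{1}$$
$$\phi''=\int(Lu-qu)^2m+\int\nabla^2_{y,\tau}U\,[(\nabla u,-u)]\,m.\tag{2}$$

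*Proof.* First treat $s$ and $\tau$ as independent. Put $\square=\partial_s-\frac12\Delta+\nabla U\cdot\nabla$. The heat equation gives $\square u=0$ and $\partial_s\int Fm=\int(\square F)m$. Direct calculation gives
$$\square u^2=-|\nabla u|^2,\qquad \square|\nabla u|^2=-\|\nabla^2u\|_{HS}^2-2\nabla^2U[\nabla u].$$
With the integrated Bochner identity, this yields
$$\partial_s\phi=-\int|\nabla u|^2m,\qquad\partial_s^2\phi=\int\big((Lu)^2+\nabla^2U[\nabla u]\big)m.$$
Since $\partial_\tau m=qm$ and $\partial_\tau u=-qu$, we also have
$$\partial_\tau\phi=-\int qu^2m,\qquad\partial_\tau^2\phi=\int(q^2+\partial_\tau^2U)u^2m,$$
$$\partial_\tau\partial_s\phi=\int\big(\nabla u\cdot\nabla(qu)+u\nabla u\cdot\nabla q\big)m=\int(-quLu+u\nabla u\cdot\nabla q)\,m.$$
Adding these along $\tau=s$ gives (1) and (2). ∎

For a fixed log-concave probability density $\mu$, write
$$Q_sh=\frac{T_s(h\mu)}{T_s\mu},\qquad\phi_h(s)=\|Q_sh\|_{L^2(T_s\mu)}^2,\qquad\phi_h(0)=\|h\|_{L^2(\mu)}^2.$$
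If $X\sim\mu$, then $Q_sh$ is the conditional expectation of $h(X)$ given $X+\sqrt sZ$. In the next lemma, (a) is from [6], (b) is close to an argument of [7], and (c) is Gross's hypercontractivity argument.

**Lemma 6.** *Let $h\in L^2(\mu)$, let $f$ be Lipschitz, and let $s>0$.*

*(a) $\phi_h(t)\le\phi_h(0)^{1-t/s}\phi_h(s)^{t/s}$ for $0\le t\le s$.*

*(b) $2\int hf\,d\mu\le\|\nabla f\|_2^2+\int_0^s\phi_h(t)\,dt+2\sqrt{\phi_h(s)}\,\|f\|_2$.*

*(c) If $\mu$ is $(1/s)$-uniformly log-concave, then $\|Q_sh\|_{L^3(T_s\mu)}\le\|h\|_{L^2(\mu)}$.*

*Proof.* By truncation, assume $h$ and $f$ are bounded. We are in case (A), with $q=0$ and $U$ convex.

(a) Lemma 5 and Cauchy–Schwarz show that $\phi_h$ is log-convex on $(0,\infty)$. Also $\phi_h\le\phi_h(0)$.

(b) Let $u=Q_th$, $v=Q_tf$ and $F(t)=\int(2uv-|\nabla v|^2)\,T_t\mu$. Polarizing (1) and applying (2) to $f$ gives
$$F'(t)\ge\int\big(2uLv+(Lv)^2\big)T_t\mu\ge-\phi_h(t).$$
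The Poincaré inequality for the posterior gives $\phi_f(0)-\phi_f(t)\le t\|\nabla f\|_2^2$. Hence $\int uv\,T_t\mu\to\int hf\,d\mu$ as $t\to0$. By convexity of $\phi_f$, it also gives $\int|\nabla v|^2T_t\mu=-\phi_f'(t)\le\|\nabla f\|_2^2$. Now integrate $F'$ over $(0,s)$.

(c) We may assume $h$ is bounded below by a positive constant. Put $u=Q_th$ and $p=2+t/s$. The derivative of $\log\|u\|_{L^p(T_t\mu)}$ in $t$ has the sign of
$$\frac1{sp^2}\operatorname{Ent}_{T_t\mu}(u^p)-\frac{p-1}2\int u^{p-2}|\nabla u|^2\,T_t\mu.$$
This is nonpositive by (T4), because $(s+t)/s=p-1$. ∎

Orthogonality to polynomials enters only through the following lemma.

**Lemma 7.** *If $\mu$ is isotropic and log-concave, $n\ge1$, $h\perp\mathcal P_n$ and $\|h\|_{L^2(\mu)}=1$, then $\|T_s(h\mu)\|_{L^1(dx)}\le(C_0n/s)^{n/2}$.*

*Proof.* Let $|F|\le1$ and $f=T_sF$. Bessel's inequality for Hermite polynomials gives $\|\nabla^nf\|_{HS}^2\le n!\,s^{-n}$ pointwise. Choose $P\in\mathcal P_{n-1}$ with $\int\nabla^k(f-P)\,d\mu=0$ for all $k<n$. Applying (T1) $n$ times gives $\|f-P\|_2^2\le C_0^nn!\,s^{-n}$. Finally, $\int F\,T_s(h\mu)\,dx=\int h(f-P)\,d\mu$. ∎

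The moving weight will control $|\nabla u+zu|^2$ for certain vectors $z$. The next inequality, of Hardy type, lets us separate the two summands.

**Lemma 8.** *Let $u\not\equiv0$ be smooth, with $u$ and $\nabla u$ of polynomial growth. Fix $x,x'\in\mathbb R^d$, and put $z=(x-x')/s$ and $S=T_s(u^2)(x)$. Then*
$$\frac{T_s(|\nabla u+zu|^2)(x)}{S}\ge\frac{|z|^2}2-\frac1s\log\frac{T_s|u|(x')}{\sqrt S}.$$

*Proof.* Let $\varrho=u^2\gamma_s(\cdot-x)/S$, a probability density. Let $H(p)$ be its relative entropy with respect to $\gamma_s(\cdot-p)$, and put $x''=x-2sz$.

The density of $\varrho$ with respect to $\gamma_s(\cdot-x'')$ is proportional to $(u(y)e^{z\cdot y})^2$. The Gaussian log-Sobolev inequality therefore gives
$$H(x'')\le2s\,T_s(|\nabla u+zu|^2)(x)/S.$$
Since $x'$ is the midpoint of $x$ and $x''$, the parallelogram law gives
$$H(x)+H(x'')=2H(x')+s|z|^2.$$
By Jensen's inequality,
$$\log T_s|u|(x')\ge\int\log|u|\,d\varrho-H(x')=\tfrac12\log S+\tfrac12H(x)-H(x').$$
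The right side equals $\frac12\log S+\frac s2|z|^2-\frac12H(x'')$. Insert the bound on $H(x'')$. ∎

## 4. The main estimate

Fix a universal $C_*$ such that $e^n(1+C^n)\le e^{C_*n}$ for all $n\ge1$, with $C$ from (T3). Put
$$K=(n/\log2d)^{1/4}.$$

**Proposition 9.** *There are universal $K_0$ and $c$ with the following property. Let $K\ge K_0$, let $\mu$ be isotropic and log-concave, and let $h\perp\mathcal P_n$ satisfy $\|h\|_{L^2(\mu)}=1$ and $\|h\|_{L^4(\mu)}\le e^{C_*n}$. Then for some $s\ge n/K$,*
$$\|T_s(h\mu)\|_{L^1(dx)}\le\exp(-cs\log^2K).$$

The proof occupies this section. We take $K$, and hence $n$, as large as needed.

### Step 1. Smoothing and truncation

Set
$$\sigma=\frac n{K^2}=K^2\log2d,\qquad\theta=(dn)^{-20},\qquad B=\{x:\theta|x|^2\le1\},\qquad s_0=C_1n,$$
where $C_1\ge8$ is chosen below. For any fixed $c$ and $C$,
$$(dn)^Ce^{-c\sigma}\to0\quad\text{as }K\to\infty,\text{ uniformly in }d.\tag{3}$$

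From now on $V$ denotes the potential of $\nu=T_\sigma\mu=e^{-V}$. It is smooth, with $0\le\nabla^2V\le I/\sigma$. By (T2), $\nu(B^c)\le\min(e^{-2n^2},\theta/2)$. Define
$$w=1_B\,T_\sigma(h\mu),\qquad\omega(s)=\|T_sw\|_{L^1(dx)}.$$
Cauchy–Schwarz gives $\|w-T_\sigma(h\mu)\|_1\le e^{-n^2}$, so
$$\big|\,\|T_{\sigma+s}(h\mu)\|_1-\omega(s)\big|\le e^{-n^2}.\tag{4}$$

We have $\sigma\le n/K$ and $s_0\log^2K\le n^2$. By (4), it suffices to find $s\in[n/K,s_0]$ with $\omega(s)\le\exp(-cs\log^2K)$. If $\omega(s_0)<e^{-n^2}$, then $s=s_0$ works. As $\omega$ is nonincreasing, we may thus assume
$$e^{-n^2}\le\omega(s)\le1\qquad(0\le s\le s_0).\tag{5}$$

Let $\nu^\circ=1_B\nu/\nu(B)$ and $g_s=T_sw/T_s\nu^\circ$. In $L^p(T_s\nu^\circ)$ we have
$$\|g_s\|_1=\omega(s),\qquad\|g_s\|_2\le1,\qquad\|g_s\|_4\le e^{C_*n}.$$
Lemma 7 and (4) give $\omega(s_0)\le(C_0/C_1)^{n/2}+e^{-n^2}$. Since $\|g\|_2\le\|g\|_1^{1/3}\|g\|_4^{2/3}$, we can fix a universal $C_1$ such that
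$$\|g_{s_0}\|_2\le e^{-n}.\tag{6}$$

### Step 2. Good base points

Let $\ell_{x'}(x)=V(x')+\nabla V(x')\cdot(x-x')$. Let $G$ be the compact set of those $x'\in B$ for which
$$V(x)\ge\ell_{x'}(x)+c_0|x-x'|-\sigma\qquad\text{for all }x\in\mathbb R^d,\tag{G1}$$
$$T_s|g_s|(x')\le e^\sigma\omega(s)\qquad\text{for all }s\in[1,s_0].\tag{G2}$$
We claim that $\nu(G)\ge1-\theta$.

*Condition (G1).* Let $X\sim\mu$, $Y=X+\sqrt\sigma Z$ and $\bar X=X-\mathbb E[X\mid Y]$. Then
$$V(x'+v)-\ell_{x'}(x'+v)=\frac{|v|^2}{2\sigma}-\log\mathbb E\big[e^{v\cdot\bar X/\sigma}\mid Y=x'\big].$$
Suppose $\operatorname{Cov}(X\mid Y=x')\le2I$. For $|v|=4c_0\sigma$, (T2) bounds this expression below by $8c_0^2\sigma-1\ge c_0|v|$. The expression is convex in $v$, nonnegative, and zero at $v=0$. It is therefore at least $c_0|v|-\sigma$ for all $v$. By Lemma 4, (G1) fails with $\nu$-probability at most $Cde^{-c\sigma}$.

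*Condition (G2).* Let $Y_s$ be Brownian motion started from $\nu^\circ$. Then $M_s=g_s(Y_s)$ is a continuous reverse martingale. With $p=1+n^{-2}$, Hölder's inequality and (5) give
$$\|M_s\|_p\le\omega(s)^{1-2/(n^2+1)}\le e^2\omega(s)\qquad(s\le s_0).$$
By Doob's inequality, $\mathbb E\sup_{t\ge s}|M_t|\le Cn^2\omega(s)$. By (5), the interval $[1,s_0]$ splits into at most $n^2$ intervals on each of which $\omega$ varies by a factor at most $e$. Hence
$$\mathbb E\sup_{1\le s\le s_0}\frac{|M_s|}{\omega(s)}\le Cn^4.$$
Since $T_s|g_s|(Y_0)=\mathbb E[|M_s|\mid Y_0]$, condition (G2) fails with $\nu^\circ$-probability at most $Cn^4e^{-\sigma}$. The claim now follows from (3).

By compactness, choose $x_1,\dots,x_J\in G$ such that
$$\sup_{x'\in G}\ell_{x'}(x)\le\max_j\ell_{x_j}(x)+1+\theta|x|^2\qquad(x\in\mathbb R^d).\tag{7}$$
The size of $J$ will play no role.

### Step 3. The weight

Let $b(z)=\sqrt{1+|z|^2}$ and $\psi=b-b^{1/2}$. Then $0\le\psi(z)\le|z|$, and
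$$\nabla^2\psi=\frac{1-\frac12b^{-1/2}}{b}\,(I-\nabla b\otimes\nabla b)+\tfrac14b^{-3/2}\,\nabla b\otimes\nabla b\ge\tfrac14b^{-3/2}I,$$
$$0\le z\cdot\nabla\psi-\psi=\tfrac12b^{1/2}-b^{-1}+\tfrac12b^{-3/2}\le\tfrac12|z|^2b^{-3/2}.$$
For a parameter $r\ge1$, put
$$\psi_r(z)=c_0r\,\psi(z/r),\qquad\eta=\frac{c_0}{4r},\qquad a(z)=\eta\,b(z/r)^{-3/2}\le\eta\le1.$$
Then
$$0\le\psi_r\le c_0|z|,\qquad\nabla^2\psi_r\ge aI,\qquad0\le z\cdot\nabla\psi_r-\psi_r\le2a|z|^2,\tag{8}$$
$$a\ge\eta/2\ \text{ if }|z|\le r,\qquad a|z|^2\ge\eta r^2/2\ \text{ if }|z|\ge r.\tag{9}$$

With $z_j=(x-x_j)/\tau$ and $\beta=\log2J$, define
$$W_j(x,\tau)=\ell_{x_j}(x)+2\theta|x|^2+\tau\psi_r(z_j),\qquad W=\frac1\beta\log\sum_je^{\beta W_j}.$$
Then $\max_jW_j\le W\le\max_jW_j+1$, and the numbers $p_j=e^{\beta(W_j-W)}$ sum to 1. The Hessian of $W$ dominates $\sum_jp_j\nabla^2W_j$. So (8) gives, for $\xi\in\mathbb R^d$ and $t\in\mathbb R$,
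$$\nabla^2_{x,\tau}W[(\xi,-t)]\ge\frac1\tau\sum_jp_j\,a(z_j)|\xi+tz_j|^2,\tag{10}$$
$$0\le-\partial_\tau W\le2\sum_jp_j\,a(z_j)|z_j|^2.\tag{11}$$

By (G1), $W\le V+\sigma+3$ on $B$. Hence
$$e^{-W(\cdot,\tau)}\ge e^{-2\sigma}\nu^\circ.\tag{12}$$
We also have the mass bound
$$\mathcal Z:=\int e^{-W(x,\tau)}dx\le e^3.\tag{13}$$
To prove it, we use the Prékopa–Leindler inequality in the manner of Maurey and Bobkov–Ledoux [18]. For $x'\in G$ and $x\in\mathbb R^d$, the bound $\nabla^2V\le I$ and (7) give
$$\begin{aligned}V((1-\theta)x'+\theta x)&\le(1-\theta)V(x')+\theta\big(\ell_{x'}(x)+\theta|x|^2+1\big)\\&\le(1-\theta)V(x')+\theta\big(W(x,\tau)+2\big).\end{aligned}$$
Therefore $1\ge\nu(G)^{1-\theta}(e^{-2}\mathcal Z)^\theta$. Since $\nu(G)^{1-\theta}\ge(1-\theta)^{1-\theta}\ge e^{-\theta}$, this proves (13).

### Step 4. The differential inequality

Apply Lemma 5, case (B), to $w$ and $W$. Write $\phi=\phi_r$ and $\lambda=-\phi'/\phi$. Fix $\tau=s$. For a function $F$ of $(j,x,y)$, put
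$$\langle F\rangle=\frac1{\phi(s)}\sum_j\iint F\,p_j(x,s)\,e^{-W(x,s)}\gamma_s(y-x)\,dx\,dy.$$
Inside these brackets, $u$ and $q$ are evaluated at $y$, while $z=z_j$ and $a=a(z_j)$. Thus $\langle u^2\rangle=1$ and $\lambda=\langle|\nabla u|^2+qu^2\rangle$. Define
$$\mathcal V=\langle(Lu-qu+\lambda u)^2\rangle,\qquad\mathcal G=\langle a|\nabla u+zu|^2\rangle,\qquad\mathcal A=\langle a|z|^2u^2\rangle.$$
The function $q$ is the posterior mean of $-\partial_\tau W$, so (11) gives
$$q\ge0,\qquad\langle qu^2\rangle\le2\mathcal A.\tag{14}$$

**Convexity.** Let $\mathcal H(x,y,\tau)=W(x,\tau)+|x-y|^2/(2s)$, with $s$ fixed. For a direction $e=(v,-t)$ in the variables $(y,\tau)$,
$$\partial_e^2U=\mathbb E_y[\partial_e^2\mathcal H]-\operatorname{Var}_y(\partial_e\mathcal H)\ge\mathbb E_y\Big[\min_\xi\nabla^2\mathcal H[(\xi,v,-t)]\Big].$$
Here $\mathbb E_y$ and $\operatorname{Var}_y$ refer to the posterior, and the inequality is that of Brascamp and Lieb. By (10), the minimum is at least
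$$\frac1s\sum_jp_j\min_\xi\big(a(z_j)|\xi+tz_j|^2+|\xi-v|^2\big)=\frac1s\sum_jp_j\frac{a(z_j)}{1+a(z_j)}|v+tz_j|^2.$$
Take $v=\nabla u(y)$ and $t=u(y)$. Then (1) and (2) give, for all $s>0$,
$$-s\lambda'=s(\log\phi)''\ge s\mathcal V+\tfrac12\mathcal G.\tag{15}$$

**Separating the two summands.** For the rest of this step, let $n/K\le s\le s_0$. Then $\sigma/s\le1/K$ and $s\ge K$.

By (12), $|u|\le e^{2\sigma}|g_s|$. By Cauchy–Schwarz,
$$\omega(s)^2\le\mathcal Z\phi(s).\tag{16}$$
Together with (G2), these give $T_s|u|(x_j)\le e^{3\sigma}\sqrt{\mathcal Z\phi}$ for every $j$.

Apply Lemma 8 with $x'=x_j$. Multiply by $p_ja(z_j)$, sum over $j$, and integrate against the probability density $\pi=Se^{-W}/\phi$, where $S=T_s(u^2)$. Since $a\le\eta$, we obtain
$$\mathcal G\ge\tfrac12\mathcal A-\frac\eta{2s}\int\log\Big(1+\frac{e^{6\sigma}\mathcal Z\phi}{S}\Big)d\pi.$$
By Jensen's inequality and (13), the integral is at most $\log(1+e^{6\sigma}\mathcal Z^2)\le8\sigma$. Hence
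$$\mathcal A\le2\mathcal G+8\eta/K.\tag{17}$$

**Recovering the frequency.** Let $\chi(y)=\mathbb E_y\big[\sum_jp_j1_{\{|z_j|\le r\}}\big]\in[0,1]$. Its gradient is $1/s$ times the posterior covariance of $x$ with a $[0,1]$-valued function. Thus $|\nabla\chi|\le1/(2\sqrt s)$. Integration by parts gives
$$\lambda\langle\chi u^2\rangle=\langle\chi|\nabla u|^2\rangle+\langle\chi qu^2\rangle+\langle u\nabla u\cdot\nabla\chi\rangle+\langle\chi u(Lu-qu+\lambda u)\rangle.$$
We bound the four terms on the right.

- By (9), the first is at most $\frac2\eta\langle a|\nabla u|^2\rangle\le\frac4\eta(\mathcal G+\mathcal A)$.
- By (14), the second is at most $2\mathcal A$.
- The third is at most $\frac12\sqrt{\lambda/s}\le\frac\lambda4+\frac1{4s}$.
- The fourth is at most $\sqrt{\mathcal V}\le s\mathcal V+\frac1{4s}$.

If $\lambda\le r^2$, then (9) also gives $\lambda\langle(1-\chi)u^2\rangle\le\frac2\eta\mathcal A$. Adding these bounds, and then using (17) and (15),
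$$\frac34\lambda\le\frac4\eta\mathcal G+\frac8\eta\mathcal A+s\mathcal V+\frac1{2s}\le\frac{20}\eta\mathcal G+s\mathcal V+\frac{65}K\le\frac{40}\eta(-s\lambda')+\frac{65}K.$$
With $C_2=320/c_0$, we have proved
$$-s\lambda'(s)\ge\frac{\lambda(s)}{C_2r}\qquad\text{whenever }\frac nK\le s\le s_0\ \text{ and }\ \frac{260}K\le\lambda(s)\le r^2.\tag{18}$$

### Step 5. Iteration over scales

Put $D_r(s)=2\sigma-\log\phi_r(s)$ and $\delta=2/C_1\le\frac14$. By (12), $\phi_r(s)\le e^{2\sigma}\|g_s\|_2^2$. So $D_r\ge0$, and (6) gives $D_r(s_0)\ge\delta s_0$.

By (15), $D_r$ is concave on $(0,\infty)$, with derivative $\lambda$. Consequently $D_r(s)/s$ is nonincreasing and $D_r(s)\ge s\lambda(s)$. Also $\psi_{2r}\le\psi_r$ by convexity, so $D_{2r}\ge D_r$.

**Claim.** *There is a universal $C_3$ such that, if $t\le s_0$ and $t'=te^{-C_3r}\ge n/K$, then*
$$D_r(t)\ge\delta r^2t\quad\Longrightarrow\quad D_r(t')\ge r^2t'.$$

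To prove this, let $t_1=\delta t/2$. For $C_3$ large we have $t'\le t_1$. If $D_r(t_1)\ge r^2t_1$, we are done.

Otherwise $D_r(t)-D_r(t_1)\ge\delta r^2t/2$, and concavity gives $\lambda(t_1)\ge\delta r^2/2\ge260/K$. Suppose that $\lambda(t')\le r^2$. Then (18) applies throughout $[t',t_1]$, and yields
$$\lambda(t')\ge\frac{\delta r^2}2\Big(\frac{\delta e^{C_3r}}2\Big)^{1/(C_2r)}>r^2$$
for $C_3$ large enough, a contradiction. So $D_r(t')\ge t'\lambda(t')>r^2t'$, which proves the claim.

Let $r_*$ be the largest power of 2 with $e^{2C_3r_*}\le K$. Then $r_*\ge c\log K$. Starting at $t=s_0$, apply the claim with $r=1,2,4,\dots,r_*$. Each conclusion supplies the next hypothesis, because $D_{2r}\ge D_r$ and $\delta\le\frac14$. We obtain
$$D_{r_*}(s)\ge r_*^2s\qquad\text{at }s=s_0e^{-C_3(2r_*-1)}\ge n/K.$$
By (13) and (16), $\omega(s)^2\le\exp(3+2\sigma-r_*^2s)\le\exp(-r_*^2s/2)$. This proves Proposition 9. ∎

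## 5. Proof of Theorem 1

If $K$ is bounded by a universal constant, the theorem follows from (T1). So assume $K$ is large, and normalize $\|f\|_4=1$. We may also assume $E_n(f;\mu)\ge e^{-n}$.

Let $P$ be the orthogonal projection of $f$ onto $\mathcal P_n$, and put $h=(f-P)/E_n(f;\mu)$. Then $h\perp\mathcal P_n$, $\|h\|_2=1$, and $\|h\|_4\le e^{C_*n}$ by (T3). Moreover $E_n(f;\mu)=\int hf\,d\mu$. Proposition 9 gives $s\ge n/K\ge\sqrt n$ with
$$\|T_s(h\mu)\|_1\le e^{-\Lambda s},\qquad\Lambda=c\log^2K\ge8.$$

We turn this $L^1$ bound into a conditional $L^2$ bound. Let $X\sim\mu$, and take two observations $Y=X+\sqrt{2s}Z$ and $Y'=X+\sqrt{2s}Z'$ with independent noises. Then
$$M:=\mathbb E[h(X)\mid Y,Y']=Q_sh\big(\tfrac12(Y+Y')\big),\qquad\mathbb E|M|\le e^{-\Lambda s}.$$
Let $\mathcal E$ be the event that $\mathbb E[|M|\mid Y]\le e^{-\Lambda s/2}$. Then $\mathbb P(\mathcal E^c)\le e^{-\Lambda s/2}$. Put $H^2=\mathbb E[h(X)^2\mid Y]$, so that $\mathbb EH^2=1$.

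Given $Y$, the law of $X$ is $1/(2s)$-uniformly log-concave. We apply Lemma 6 to this law at time $2s$, writing $\phi_h^Y$ for its decay function. On $\mathcal E$, part (c) gives
$$\phi_h^Y(2s)=\mathbb E[M^2\mid Y]\le\mathbb E[|M|\mid Y]^{1/2}\,\mathbb E[|M|^3\mid Y]^{1/2}\le e^{-\Lambda s/4}H^{3/2}.$$
Part (a) then gives $\phi_h^Y(t)\le(1+H^2)e^{-\Lambda t/8}$ for $0\le t\le2s$.

Apply part (b) to $\alpha f$ with $\alpha>0$, and integrate over $\mathcal E$:
$$\mathbb E[h(X)f(X)1_{\mathcal E}]\le\frac\alpha2\|\nabla f\|_2^2+\frac8{\alpha\Lambda}+\sqrt2\,e^{-\Lambda s/8}.$$
By Hölder's inequality, the contribution of $\mathcal E^c$ is at most $\|h\|_2\|f\|_4\,\mathbb P(\mathcal E^c)^{1/4}\le e^{-\Lambda s/8}$. Optimizing over $\alpha$,
$$E_n(f;\mu)\le\frac{4\|\nabla f\|_2}{\sqrt\Lambda}+3e^{-\sqrt n}.$$
Since $\sqrt\Lambda\ge c\log(2+n/\log2d)$, the theorem follows. ∎

## 6. Proof of Theorem 2

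We may assume $n\ge1$. We work with $\mu=\rho^{\otimes d}$, where $\rho(t)=\frac12e^{-|t|}$; rescaling to isotropic position only changes constants. In this section $\|g\|^2=\int_{\mathbb R}g^2e^{-|t|}dt$.

**Lemma 10.** *Every real polynomial $P$ of degree at most $n$ in one variable satisfies*
$$|P(x+i)|\le Ce^{|x|/2}\Big(1+\frac n{1+|x|}\Big)\|P\|\qquad(x\in\mathbb R).$$

*Proof.* Let $\|P\|=1$, so that $\int_{-n}^nP^2\le e^n$. Expand $P$ in Legendre polynomials on $[-n,n]$, and use $|L_k(v)|\le(2|v|)^k$ for $|v|\ge1$. For $|t|\ge n$ this gives
$$P(t)^2\le e^n\frac{(n+1)^2}{2n}\Big(\frac{2|t|}n\Big)^{2n}\le\Big(\frac{5|t|}n\Big)^{2n}.$$
Put $N=10n$. Define $\Omega(t)=|t|/2$ for $|t|\le N$, and $\Omega(t)=5n(1+\log(|t|/N))$ for $|t|\ge N$. Then $|P|\le e^\Omega$ outside $[-N,N]$.

Let $\Pi(t)=1/(\pi(1+t^2))$. We have $\int(P^2e^{-2\Omega})(x+t)\,\Pi(t)\,dt\le2$. Subharmonicity of $\log|P|$ and Jensen's inequality give
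$$\log|P(x+i)|\le\int\log|P(x+t)|\,\Pi(t)\,dt\le\int\Omega(x+t)\Pi(t)\,dt+1.$$

The function $\Omega$ is even and subadditive, and it is concave on $[0,\infty)$. So $\Omega(x+t)+\Omega(x-t)-2\Omega(x)$ is nonpositive for $0\le t\le|x|$, and is always at most $2\Omega(t)$. Therefore
$$\int\Omega(x+t)\Pi(t)\,dt\le\Omega(x)+2\int_{|x|}^\infty\Omega\,\Pi\le\frac{|x|}2+\frac1{2\pi}\log_+\frac{1+N^2}{1+x^2}+1.$$
The lemma follows. ∎

**The test function.** Put $R=\log2d$. Let $\xi$ be the least multiple of $2\pi$ exceeding $C_4+\log(1+n/R)$, where $C_4$ is a large constant. Define
$$F(t)=\frac{1-\cos\xi(t-R)}{\xi}\,1_{[R,R+1]}(t),\qquad f(x)=\max_{i\le d}F(x_i).$$
Both functions are 1-Lipschitz.

Let $X\sim\mu$ and $M=\max_{i\ge2}F(X_i)$, with $M=0$ if $d=1$. Then $\mathbb P(M=0)\ge1-\frac d2e^{-R}=\frac34$, and
$$\mathbb E[f(X)\mid X_1=t]=\mathbb EM+g(t),\qquad g=\Theta\circ F,\qquad\Theta(v)=\int_0^v\mathbb P(M\le v')\,dv'.$$
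For any $P\in\mathcal P_n$, independence of the coordinates gives
$$\operatorname{Var}(f-P)\ge\sum_i\operatorname{Var}\mathbb E[f-P\mid X_i].$$
Each $\mathbb E[P\mid X_i]$ is a polynomial of degree at most $n$ in $X_i$. Hence
$$E_n(f;\mu)\ge\sqrt d\,E_n(g;\rho).\tag{19}$$

**The one-dimensional bound.** Let $k(t)=-\cos\xi(t-R)\,e^{-(t-R)^2}$. On $[R,R+1]$, the function $g$ has period $2\pi/\xi$ and satisfies $0\le g\le2/\xi$.

Because $\Theta(v)-\frac34v$ is nondecreasing, the mean of $-g(t)\cos\xi(t-R)$ over a period is at least $3/(8\xi)$. The Gaussian factor is at least $1/e$ on $[R,R+1]$, and it varies by at most $2\pi/\xi$ over each period. Thus
$$\int gk\ge\frac3{8e\xi}-\frac{4\pi}{\xi^2}\ge\frac1{10\xi}.$$

Let $P$ be the orthogonal projection of $g$ onto the polynomials of degree at most $n$ in $L^2(\rho)$. Then $\|P\|\le\|g\|\le2e^{-R/2}/\xi$. Shifting the contour to $\mathbb R+i$ gives
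$$\Big|\int Pk\Big|\le\Big|\int P(t)e^{i\xi(t-R)-(t-R)^2}dt\Big|\le e^{1-\xi}\int|P(t+i)|\,e^{-(t-R)^2}dt.$$
Apply Lemma 10, together with $\frac1{1+|t|}\le\frac{1+|t-R|}{1+R}$. For $C_4$ large,
$$\Big|\int Pk\Big|\le Ce^{-\xi}e^{R/2}(1+n/R)\|P\|\le\frac1{20\xi}.$$
It follows that
$$\frac1{20\xi}\le\int(g-P)k\le\|g-P\|\Big(\int k^2e^{|t|}dt\Big)^{1/2}\le Ce^{R/2}E_n(g;\rho).$$
Since $e^{R/2}=\sqrt{2d}$, inequality (19) gives
$$E_n(f;\mu)\ge\frac c\xi\ge\frac{c'}{\log(2+n/\log2d)}.\qquad∎$$
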